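# Deterministic Weighted Path Following for Tall Linear Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fastest known algorithms for linear programs with many more constraints than variables are randomized, since they estimate leverage scores by sketching. We present the *Deterministic Weighted Path Following* (DWPF) algorithm, which solves a dense linear program with $n$ constraints and $d\le n$ variables to accuracy $\delta$ in $\tilde O(nd^{3/2}\log(1/\delta))$ operations. This matches the randomized bound of Lee and Sidford for dense matrices. For tall programs it improves the deterministic bounds $\tilde O(nd^{\omega-1/2})$, $\tilde O(nd^2)$ and $\tilde O(n^\omega)$, where $\omega$ is the matrix multiplication exponent. The main ingredient is a deterministic data structure that maintains all $n$ leverage scores and an approximate inverse Hessian at an amortized cost of $\tilde O(nd)$ per iteration. Only $\omega<5/2$ is needed.

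## 1 Introduction

This paper concerns the linear program
$$\min_{x\in\mathcal X}c^\top x,\qquad \mathcal X=\{x\in\mathbb R^d: Ax\ge b\},\tag{1.1}$$
where $A\in\mathbb R^{n\times d}$ is dense and $n\ge d$. We are interested in the *tall* case, where $n$ is polynomially larger than $d$. Running times in this section omit the factor $\log(1/\delta)$.

Path following with the logarithmic barrier takes $\tilde O(\sqrt n)$ iterations (Renegar, 1988). Lee and Sidford (2019) lowered this to $\tilde O(\sqrt d)$ by weighting each constraint according to its *leverage score*. An iteration then has three tasks: multiplying by $A$, solving a system in a matrix $A^\top WA$, and refreshing the $n$ scores. The first costs $O(nd)$. Done from scratch, the other two cost about $nd^{\omega-1}$. Using random projections and row sampling, Lee and Sidford (2015) obtained a total of $\tilde O(\sqrt d(\mathrm{nnz}(A)+d^2))$, which is $\tilde O(nd^{3/2})$ for dense $A$.

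Van den Brand (2020) asked whether deterministic algorithms can match the randomized ones. There were two leading randomized bounds at the time. He derandomized the $\tilde O(n^\omega)$ bound of Cohen, Lee and Song (2019), which answers the question when $n=O(d)$. To our knowledge the other bound, that of Lee and Sidford, has had no deterministic counterpart.

The obstacle is that about $n/d$ rows change their weight appreciably in each iteration. Once $n\ge d^2$, the exact update of the inverse can have full rank, and passing it through all $n$ scores costs as much as recomputing them. We show that the combined update of $\ell$ consecutive iterations can be replaced deterministically by one of rank $\tilde O(\ell^2)$, whatever the value of $n$, and that the resulting errors remain multiplicative.

### 1.1 Contributions and related work

We give a deterministic algorithm for Problem (1.1) that uses $\tilde O(nd^{3/2})$ operations for all $n\ge d$ (Theorem 3.6). This derandomizes the Lee–Sidford bound for dense matrices. It rests on a deterministic solution of the leverage score and inverse maintenance problems (Theorem 3.2).

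The earlier deterministic bounds are as follows.

- Vaidya (1989a) obtained $\tilde O(n^{3/2}d)$.
- Cutting-plane methods give $\tilde O(nd^2+d^{\omega+1})$ (Vaidya, 1989b), recently improved to $\tilde O(nd^2)$ (Obozov and Gasnikov, 2026).
- The bound of van den Brand (2020) is never below $n^\omega$.
- An $\tilde O(\sqrt d)$-iteration method with exactly recomputed scores costs $nd^{\omega-1/2+o(1)}$.

With the recent bound $\omega\le 9/4$ (OpenAI, 2026; see also Pass, 2026), the last two are about $n^{9/4}$ and $nd^{7/4}$. Our bound is polynomially smaller than all four when $n\ge d^{6/5+\Omega(1)}$. Rectangular matrix multiplication lowers the last bound, and its exponent approaches ours as $\log n/\log d\to\infty$ (Lotti and Romani, 1983). We know of no finite ratio at which it reaches ours.

We do not match the best randomized bounds, $\tilde O(nd+d^3)$ (van den Brand et al., 2020) and $\tilde O(nd+d^{5/2})$ (van den Brand et al., 2021). These use heavy-hitter sketches to avoid reading $A$ in every iteration.

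Our outer iteration is a variant of the method of van den Brand et al. (2020). The weight function and the unequal primal and dual step lengths are theirs, and the mixed norm and the potential function go back to Lee and Sidford (2019). We give a complete analysis because we need exact feasibility and a deterministic start.

Lazy updates on a dyadic schedule appear in Cohen, Lee and Song (2019) and Lee and Vempala (2021). Jiang, Kathuria, Lee, Padmanabhan and Song (2020) used low-rank spectral updates for semidefinite programming. For matrices with $O(d)$ rows, leverage scores are maintained with randomization by Jiang, Lee, Song and Wong (2020), and deterministically by Obozov and Gasnikov (2026). Counting selected rows by a determinant is familiar from online row sampling (Cohen, Musco and Pachocki, 2016). The new part is the deterministic compression of updates that involve arbitrarily many rows, together with the treatment of increases and decreases on opposite sides of the inverse.

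## 2 Preliminaries

The rows of $A$ are $a_i^\top$. Products, quotients, powers and functions of vectors are taken entrywise. We write $\|h\|_v^2=\sum_iv_ih_i^2$ for a vector $v\ge0$, and $\|\phi\|_H^2=\phi^\top H\phi$ for a matrix $H\succ0$. For nonnegative vectors, $w'\approx_\beta w$ means $e^{-\beta}w\le w'\le e^\beta w$. The same notation is used for matrices in the semidefinite order. We set $L=\ln(4n)$, and $\tilde O$ hides powers of $L$.

We count exact real operations: arithmetic, comparisons, square roots, exponentials and logarithms. Two $m\times m$ matrices can be multiplied in $O(m^{5/2})$ operations (Coppersmith and Winograd, 1982). By blocking,
$$\text{an } m_1\times m_2 \text{ by } m_2\times m_3 \text{ product costs } O\big(m_1m_2m_3/\sqrt{\min_i m_i}\big).\tag{2.1}$$
Block recursion gives the inverse and the Cholesky factor of a positive definite $m\times m$ matrix in $O(m^{5/2})$ operations (Bunch and Hopcroft, 1974).

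### 2.1 Leverage scores

Let $A$ have full column rank. For $w>0$ and $W=\mathrm{Diag}(w)$, define
$$H(w)=A^\top WA,\qquad P(w)=W^{1/2}AH(w)^{-1}A^\top W^{1/2}.$$
The leverage scores $\sigma(w)$ form the diagonal of $P(w)$, and the regularized scores are $\tau(w)=\sigma(w)+d/n$. We write $P^{(2)}$ for the entrywise square of $P$. The following facts are standard.

**Lemma 2.1.** Let $\sigma=\sigma(w)$ and $P=P(w)$.

1. $0\le\sigma\le1$, $\sum_i\sigma_i=d$, and $0\preceq P^{(2)}\preceq\mathrm{Diag}(\sigma)$.
2. $|(P^{(2)}g)_i|\le\sigma_i\|g\|_\sigma$ for all $g$ and $i$.
3. The derivative of $\sigma(we^{r\xi})$ at $r=0$ is $(\mathrm{Diag}(\sigma)-P^{(2)})\xi$.
4. If $w'\approx_\beta w$, then $H(w')\approx_\beta H(w)$ and $\sigma(w')\approx_{2\beta}\sigma$. If $w'\ge w$ and $w'_i=w_i$, then $\sigma_i(w')\le\sigma_i$.

The weights that we need to track change slowly, in the following sense.

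**Assumption 1 (Stability).** The vectors $w_0,w_1,\dots$ arrive one at a time, and $\xi_t=\ln w_{t+1}-\ln w_t$ satisfies $\|\xi_t\|_\infty\le1$ and $\|\xi_t\|_{\tau(w_t)}\le1$.

To turn this into a statement about eigenvalues we use the formula for the Riemannian distance between positive definite matrices.

**Theorem 2.2 (Bhatia, 2007, Theorem 6.1.6).** Let $X(r)$ be a piecewise smooth path of positive definite matrices from $X_0$ to $X_1$, and let $\nu_j$ be the eigenvalues of $X_0^{-1}X_1$. Then
$$\Big(\sum_j\ln^2\nu_j\Big)^{1/2}\le\int\|X^{-1/2}\dot XX^{-1/2}\|_F\,dr.$$

### 2.2 Weighted path-following algorithms

We first solve Problem (1.1) from a given interior point. Theorem 3.6 removes this requirement. Let $\mathrm{osc}(g)=\max_{x,x'\in\mathcal X}g^\top(x-x')$.

**Assumption 2 (Starting point).** The set $\mathcal X$ is bounded. We are given $x_0$ with $Ax_0>b$, a number $\rho\ge1$ with $Ax-b\le\rho(Ax_0-b)$ on $\mathcal X$, and a positive number $\Gamma\ge\mathrm{osc}(c)$.

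Our parameters are
$$\alpha=\frac1{8L},\quad N=\frac{14}\alpha,\quad \varepsilon=\varepsilon_0\alpha,\quad\lambda=\frac{\ln(10Nn^2)}\varepsilon,\quad\gamma=\eta=\frac\alpha{16\lambda},\quad\kappa=\frac{\varepsilon\gamma}{2N\sqrt d},\quad\zeta=\frac{\varepsilon\gamma}{4N},$$
where $\varepsilon_0>0$ is a sufficiently small absolute constant. Thus $\gamma\le\varepsilon$, $\gamma=\Theta(L^{-3})$ and $\kappa=\Theta(L^{-5}d^{-1/2})$.

A *state* is a triple $(x,y,\pi)$ with $s=Ax-b>0$ and $y,\pi\in\mathbb R^n_{>0}$. The vector $\pi$ serves only for initialization and equals $\mathbf 1$ afterwards. With a state we associate
$$v=ys,\qquad w=y/s,\qquad\tilde w=\pi v^{1-2\alpha}/s^2,\qquad z=\ln v-\ln\tau(\tilde w).$$
The state is *central* if $\|z\|_\infty\le\varepsilon$. A central state has $\sum_iv_i\le3d$. If moreover $A^\top y=c/\mu$, then $\mu y$ is dual feasible and
$$c^\top x-b^\top(\mu y)=\mu\sum_iv_i\le3d\mu.\tag{2.2}$$
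Steps are measured in the mixed norm $\|h\|=\max\{\|h\|_\infty,N\|h\|_v\}$.

## 3 Deterministic Weighted Path Following Algorithm

Two questions must be answered before this framework yields a fast deterministic method.

1. Can $\tau(\tilde w)$ and $H(w)^{-1}$ be approximated, without sketching, at the cost of $\tilde O(1)$ multiplications by $A$ per iteration?
2. Do such approximations suffice to reach a central state and to stay central while $\mu$ decreases?

The DWPF algorithm (Algorithm 1) runs two copies of a data structure Maintain (Algorithm 2), one on the vectors $\tilde w$ and one on the vectors $w$. Each step moves $z$ toward zero, and also applies small perturbations $f$ and $f'$ that produce the progress.

> **Algorithm 1: Deterministic Weighted Path Following (DWPF)**
>
> **Input:** $A,b,c$, the data of Assumption 2, and $\delta\in(0,1)$.
>
> 1. Set $x\leftarrow x_0$, $v_0\leftarrow\tau(s^{-2})$, $y\leftarrow v_0/s$ and $\pi\leftarrow\pi_0=v_0^{2\alpha-1}$.
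> 2. *Phase 1.* Repeat $T_1=\lceil L/\kappa\rceil$ times: Step$(0,-\ln\pi_0/T_1)$.
> 3. *Phase 2.* Repeat $T_2=\lceil\ln(3d\rho/\zeta)/\kappa\rceil$ times: Step$(-\kappa\mathbf 1,0)$. Then set $\mu\leftarrow\Gamma/\zeta$ and do one Step$(f,0)$ with $f=(\bar w/y)\,\big(AH(\bar w)^{-1}(c/\mu-A^\top y)\big)$, where $\bar w$ comes from line (c) of that step.
> 4. *Phase 3.* Repeat $T_3=\lceil2\ln(3d/(\delta\zeta))/\kappa\rceil$ times: Step$(\kappa\mathbf 1,0)$ and $\mu\leftarrow\mu/(1+\kappa)$.
> 5. Return $x$ and $\mu y$.
>
> **Step$(f,f')$:**
>
> (a) Pass $\tilde w$ to the first copy of Maintain and receive $\bar\sigma\approx_\eta\sigma(\tilde w)$. Set $\bar z=\ln v-\ln(\bar\sigma+d/n)$.
>
> (b) Let $h$ minimize $\langle\sinh(\lambda\bar z),h\rangle$ subject to $\|h\|\le\gamma$.
>
> (c) In Phase 1, set $\Delta x=0$ and $\Delta y=(1+2\alpha)yh$. Otherwise pass $w$ to the second copy, receive $\bar w\approx_\eta w$ and $H(\bar w)^{-1}$, and set
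> $$\phi=H(\bar w)^{-1}A^\top(\bar wsh),\quad\Delta x=(1-2\alpha)\phi,\quad\Delta y=(1+2\alpha)\bar w(sh-A\phi).$$
>
> (d) Update $x\leftarrow x+\Delta x$, $y\leftarrow y+\Delta y+yf$ and $\pi\leftarrow\pi e^{f'}$.

**Remark (Exact feasibility).** The inverse in line (c) is exact for $\bar w$, so $A^\top\Delta y=0$ after Phase 1. Only the perturbation $f$ then changes $A^\top y$.

**Remark (Computing the direction).** Put $g=\sinh(\lambda\bar z)$. By the optimality conditions, a minimizer in line (b) is $h_i=-\mathrm{sign}(g_i)\min\{\gamma,r|g_i|/v_i\}$, where $r\in(0,\infty]$ is the largest value with $N\|h\|_v\le\gamma$. Sorting the ratios $|g_i|/v_i$ finds it in $O(nL)$ operations.

### 3.1 Leverage score maintenance

The basic tool replaces an update $B^\top B$ by one whose rank depends only on its significant eigenvalues. Let $p=O(L)$ be the least power of two with $2^p\ge2d$.

**Lemma 3.1 (Deterministic compression).** Let $B\in\mathbb R^{m\times d}$ with $m\le d$, let $G\succ0$ and $\theta\in(0,1]$, and let $\nu_j$ be the eigenvalues of $I+GB^\top B$. In $O(d^2\sqrt m\,L)$ operations one can compute a matrix $Z=\mathrm{Compress}(B,G)$ with
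$$Z^\top Z\preceq B^\top B\preceq Z^\top Z+\theta G^{-1}.$$
The number of rows of $Z$ is at most $m$, and also at most
$$1+\frac{3p}\theta\sum_{j:\ \nu_j>1+\theta/4}\ln\nu_j .$$

An error that is small relative to a matrix stays small when the matrix grows, but not when it shrinks. We therefore pass through the entrywise maximum of the old and new weights. On the way up we compress the growth of the Hessian. On the way down we compress the growth of its inverse.

Let $K$ be the least nonnegative integer with $4^K\ge d$, and put $\theta=\eta/(3(K+1))$ and $\beta=\theta/(20(K+1))$. At time $t$ we store

- a vector $\bar w_t$, the matrix $H_t=H(\bar w_t)$ and its inverse $G_t$;
- a matrix $\tilde G_t\succ0$ and the numbers $q_{t,i}=a_i^\top\tilde G_ta_i$.

> **Algorithm 2: Maintain$(w_t)$**
>
> 1. If $2^K$ divides $t$, set $\bar w_t=w_t$ and $\tilde G_t=G_t$, compute everything from scratch, and go to line 7.
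> 2. Let $\ell$ be the largest power of two dividing $t$, and let $t'=t-\ell$.
> 3. Let $\mathcal I=\{i:|\ln w_{t,i}-\ln w_{t',i}|>\beta\}$. Set $\bar w_{t,i}=w_{t,i}$ for $i\in\mathcal I$, and $\bar w_{t,i}=\bar w_{t',i}$ otherwise.
> 4. Let $H^\vee=H(\max\{\bar w_{t'},\bar w_t\})$ and $G^\vee=(H^\vee)^{-1}$. Compute these, $H_t$, $G_t$, and matrices $B,C$ with at most $\min\{|\mathcal I|,d\}$ rows such that $H^\vee=H_{t'}+B^\top B$ and $G_t=G^\vee+C^\top C$.
> 5. Compute $Z=\mathrm{Compress}(B,G_{t'})$ and $Y=\mathrm{Compress}(C,H^\vee)$.
> 6. Set $\tilde G_t=(\tilde G_{t'}^{-1}+Z^\top Z)^{-1}+Y^\top Y$, and obtain $q_t$ from $q_{t'}$ through this low-rank update.
> 7. Return $\bar w_t$, $G_t$ and $\bar\sigma_t=w_tq_t$.

**Theorem 3.2 (Deterministic maintenance).** Let $\eta\in(0,1]$. Under Assumption 1, Algorithm 2 returns at every time $t$ a vector $\bar w_t\approx_\eta w_t$, the matrix $H(\bar w_t)^{-1}$, and a vector $\bar\sigma_t\approx_\eta\sigma(w_t)$. Processing $w_0,\dots,w_T$ takes
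$$O\big(nd^{3/2}+T\,nd\,\eta^{-2}L^5\big)$$
operations. The inputs may depend on earlier outputs.

### 3.2 Centrality

A step changes $z$ by $h$, up to an error that is slightly smaller than the step size.

**Lemma 3.3.** Consider a step from a central state, with $\pi=\mathbf 1$ unless the step belongs to Phase 1. Suppose that $\bar w\approx_\eta w$, $\|h\|\le\gamma$ and $\|f\|,\|f'\|\le\varepsilon\gamma$. Then the result is a state, and in the norm of the old state
$$\|\Delta z-h\|\le(1-\alpha)\gamma,\qquad\|\Delta\ln\tilde w\|\le2\gamma,\qquad\|\Delta\ln w\|=O(\gamma).$$

The margin $\alpha\gamma$ lets a potential function absorb the errors in $\bar z$.

**Theorem 3.4 (Centrality of the DWPF algorithm).** Under Assumption 2, every state of Algorithm 1 is central, and the sequences passed to both copies of Maintain satisfy Assumption 1.

### 3.3 Complexity analysis

By Theorems 3.2 and 3.4, an iteration has amortized cost $\tilde O(nd)$. Table 1 lists the resulting costs.

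| Phase | Purpose | Iterations | Operations |
|---|---|---|---|
| 1 | Find the weights | $\tilde O(\sqrt d)$ | $\tilde O(nd^{3/2})$ |
| 2 | Reach the central path of $c$ | $\tilde O(\sqrt d\log(n\rho))$ | $\tilde O(nd^{3/2}\log(n\rho))$ |
| 3 | Reduce the duality gap | $\tilde O(\sqrt d\log(n/\delta))$ | $\tilde O(nd^{3/2}\log(n/\delta))$ |

*Table 1: Complexity of the DWPF algorithm.*

**Theorem 3.5.** Under Assumption 2, Algorithm 1 returns a strictly feasible primal–dual pair with duality gap at most $\delta\Gamma$. It uses $O(nd^{3/2}L^{16}\ln(4n\rho/\delta))$ operations.

**Theorem 3.6 (Deterministic linear programming).** Let $n\ge d$ and $\delta\in(0,1)$. Suppose that Problem (1.1) has an optimal solution $x^*$ with $\|x^*\|_\infty\le R$, where $R>0$ is given. A deterministic algorithm computes $x$ with
$$c^\top x\le c^\top x^*+\delta R\|c\|_1,\qquad a_i^\top x\ge b_i-\delta\big(R\|a_i\|_1+|b_i|\big)\quad(1\le i\le n),$$
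in $\tilde O(nd^{3/2}\log(n/\delta))$ operations.

**Remark 3.7 (Sparse rows).** If each row of $A$ has at most $k$ nonzero entries, the same algorithm can be run in $\tilde O((nk^{3/2}\sqrt d+d^3)\log(n/\delta))$ operations. Exact recomputation of the scores would have $k^2$ in place of $k^{3/2}$.

## Conclusion

The leverage scores and inverse Hessians needed by an $\tilde O(\sqrt d)$-iteration interior point method can be maintained deterministically for the price of a few multiplications by a dense constraint matrix. The $\tilde O(nd^{3/2})$ bound of Lee and Sidford therefore does not require randomness.

Three questions remain open. The first is whether a deterministic algorithm can reach the nearly linear randomized bound, which is smaller than ours by a factor of up to $\sqrt d$. The second is whether $k^{3/2}$ in Remark 3.7 can be lowered to $k$. The third is the bit complexity, which we have not analyzed. The algorithm relies on fast matrix multiplication and we report no experiments.

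# Supplementary material

**Outline.**

- Appendix A proves the facts on leverage scores and the compression lemma.
- Appendix B analyzes the data structure.
- Appendix C proves that the iterates stay central.
- Appendix D derives the complexity bounds.

## A Leverage scores and compression

**Proof of Lemma 2.1.** The matrix $P$ is an orthogonal projection of rank $d$. Hence $0\le\sigma\le1$, $\sum_i\sigma_i=d$, $\sum_jP_{ij}^2=\sigma_i$ and $P_{ij}^2\le\sigma_i\sigma_j$. The Schur product theorem gives $P^{(2)}\succeq0$, and $\mathrm{Diag}(\sigma)-P^{(2)}$ is a graph Laplacian. This proves part 1. For part 2,
$$|(P^{(2)}g)_i|\le\sqrt{\sigma_i}\sum_j|P_{ij}|\sqrt{\sigma_j}\,|g_j|\le\sigma_i\|g\|_\sigma$$
by the Cauchy–Schwarz inequality. Parts 3 and 4 follow from $\sigma_i=w_i\,a_i^\top H(w)^{-1}a_i$, by differentiation and by monotonicity of the inverse. ∎

For a matrix $F\succeq0$ and an index set $J$ with $F_{JJ}\succ0$, write $F^J=F-F_{:J}F_{JJ}^{-1}F_{J:}\succeq0$ for the Schur complement.

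**Lemma A.1 (Selection).** Given an $m\times m$ matrix $F\succeq0$ and $\vartheta\ge0$, one can find in $O(m^{5/2})$ operations a set $J$ such that $F_{JJ}\succ0$, $\det F_{JJ}\ge\vartheta^{|J|}$, and every diagonal entry of $F^J$ is at most $\vartheta$.

*Proof.* Start with $J=\emptyset$, scan $j=1,\dots,m$, and add $j$ to $J$ whenever $F^J_{jj}>\vartheta$. The determinant of $F_{JJ}$ is the product of the accepted pivots. Diagonal entries of $F^J$ only decrease as $J$ grows, and they vanish on $J$. This gives the stated properties.

To perform the scan quickly, run it recursively on the leading half of the indices, obtaining $J_1$. Then run it on the trailing principal block of $F^{J_1}$. The result is the same, because a Schur complement can be taken in two stages. The cost satisfies $T(m)\le2T(\lceil m/2\rceil)+O(m^{5/2})$. ∎

With $\vartheta=0$ we get $F^J=0$. A Cholesky factorization of $F_{JJ}^{-1}$ then writes $F=B^\top B$, where $B$ has at most $m$ rows.

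**Proof of Lemma 3.1.** Form $M=BGB^\top$, and form $F=(2M/\theta)^p$ by repeated squaring. Apply Lemma A.1 to $F$ with $\vartheta=1$. Let $\Pi$ be the orthogonal projection onto the column space of $U=F_{:J}$. Factor $U^\top U=EE^\top$ and return $Z=E^{-1}U^\top B$. This matrix has $|J|\le m$ rows, and $Z^\top Z=B^\top\Pi B\preceq B^\top B$. The cost follows from (2.1).

*Error.* If $u$ is a unit vector with $\Pi u=0$, then
$$u^\top Fu=u^\top F^Ju\le\operatorname{trace}F^J\le m\le2^p.$$
Jensen's inequality gives $(2u^\top Mu/\theta)^p\le u^\top Fu$, so $u^\top Mu\le\theta$. Thus $(I-\Pi)M(I-\Pi)\preceq\theta I$. This matrix has the same nonzero eigenvalues as $G^{1/2}B^\top(I-\Pi)BG^{1/2}$. Therefore $B^\top B-Z^\top Z\preceq\theta G^{-1}$.

*Number of rows.* By interlacing and the inequality $1+r\ge2\sqrt r$,
$$\det(I+F)\ge\det(I+F_{JJ})\ge2^{|J|}\sqrt{\det F_{JJ}}\ge2^{|J|}.$$
The nonzero eigenvalues of $M$ are the nonzero numbers $\nu_j-1$, so
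$$|J|\le\sum_j\log_2\Big(1+\big(2(\nu_j-1)/\theta\big)^p\Big).$$
The terms with $\nu_j\le1+\theta/4$ sum to at most $d2^{-p}/\ln2<1$. By Bernoulli's inequality, each other term is at most
$$p\log_2\big(1+2(\nu_j-1)/\theta\big)\le\frac{2p}\theta\log_2\nu_j\le\frac{3p}\theta\ln\nu_j.\qquad∎$$

## B Leverage score maintenance

The next lemma bounds the spectral change over a window of iterations, independently of the number of rows that take part in it.

**Lemma B.1.** Suppose Assumption 1 holds. Let $t'<t$, $\ell=t-t'$ and $w^*=\max\{w_{t'},w_t\}$. For either choice $w^\circ\in\{w_{t'},w_t\}$, the eigenvalues $\nu_j^*$ of $H(w^\circ)^{-1}H(w^*)$ satisfy $\sum_j\ln^2\nu^*_j\le9\ell^2$.

*Proof.* Interpolate by $w(r)=w_ke^{(r-k)\xi_k}$ for $r\in[k,k+1]$. For $r\in[t',t]$ put
$$\hat w(r)=\max\{w^\circ,w(r)\},\qquad X(r)=H(\hat w(r)).$$
This path joins $H(w^\circ)$ and $H(w^*)$, and $\ln\hat w$ is piecewise linear in $r$. Let $\chi$ be the derivative of $\ln\hat w$ at a point $r\in(k,k+1)$ where it exists. By Lemma 2.1(1),
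$$\|X^{-1/2}\dot XX^{-1/2}\|_F^2=\chi^\top P(\hat w)^{(2)}\chi\le\sum_i\sigma_i(\hat w)\chi_i^2.$$
If $\chi_i\ne0$, then $\chi_i=\xi_{k,i}$ and $\hat w_i(r)=w_i(r)$. Since $\hat w(r)\ge w(r)\approx_1w_k$, Lemma 2.1(4) gives $\sigma_i(\hat w)\le\sigma_i(w(r))\le e^2\sigma_i(w_k)$. The path therefore has speed at most $e<3$, and Theorem 2.2 applies. ∎

**Proof of Theorem 3.2.**

*Accuracy.* Let the *depth* of $t$ be the number of ones among its lowest $K$ binary digits. Line 1 handles depth zero. Otherwise the depth of $t'$ is one less than that of $t$. We claim that at depth $j$
$$\bar w_t\approx_{j\beta}w_t,\qquad\tilde G_t\approx_{2j\theta}G_t.\tag{B.1}$$

The first relation follows from line 3 by induction. For the second, Lemma 3.1 gives
$$H_{t'}+Z^\top Z\approx_\theta H^\vee,\qquad G^\vee+Y^\top Y\approx_\theta G_t.$$
The relation $\approx$ is preserved by inversion, and by adding the same positive semidefinite matrix to both sides. Starting from $\tilde G_{t'}\approx_{(2j-2)\theta}G_{t'}$, we obtain
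$$(\tilde G_{t'}^{-1}+Z^\top Z)^{-1}\approx_{(2j-1)\theta}G^\vee,$$
and then $\tilde G_t\approx_{2j\theta}G_t$. This proves (B.1). As $2K\theta+K\beta\le\eta$, the outputs have the stated accuracy.

*Rank of the compressed updates.* In the two calls of line 5, the numbers $\nu_j$ of Lemma 3.1 are the eigenvalues of $G_{t'}H^\vee$ and of $H^\vee G_t$, respectively. By (B.1),
$$H^\vee\approx_{K\beta}H(w^*),\qquad H_{t'}\approx_{K\beta}H(w_{t'}),\qquad H_t\approx_{K\beta}H(w_t).$$
Sort the eigenvalues and let $\nu_j^*$ be as in Lemma B.1, with the corresponding choice of $w^\circ$. The Courant–Fischer theorem gives
$$\ln\nu_j\le\ln\nu_j^*+2K\beta\le\ln\nu_j^*+\theta/10.$$
If $\nu_j>1+\theta/4$, then $\ln\nu_j\ge\theta/5$, and so $\ln\nu_j^*\ge\frac12\ln\nu_j\ge\theta/10$. For these indices $\ln\nu_j\le(20/\theta)\ln^2\nu_j^*$. By Lemmas B.1 and 3.1, each of $Z$ and $Y$ has at most
$$r_\ell=\min\{d,\ 1+540\,p\,\ell^2/\theta^2\}\tag{B.2}$$
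rows.

*Cost of lines 3 to 5.* Since $\tau\ge d/n$, Assumption 1 gives $\|\xi_k\|_2\le\sqrt{n/d}$. Hence
$$|\mathcal I|\le\frac{n\ell^2}{d\beta^2}.$$
Also $\ell\le2^{K-1}<\sqrt d$. Put $m=\min\{|\mathcal I|,d\}$. Because $d\le n$,
$$d^2\sqrt m\le nd\ell/\beta.\tag{B.3}$$

Scaling rows of $A$ indexed by $\mathcal I$ gives matrices $B$ and $B'$ with $H^\vee=H_{t'}+B^\top B=H_t+B'^\top B'$. If $|\mathcal I|>d$, we form $B^\top B$ and $B'^\top B'$ and refactor them by Lemma A.1, so that both factors have at most $d$ rows. This costs $O(|\mathcal I|d^{3/2})=O(nd\ell/\beta^2)$.

The Woodbury identity now gives
$$G^\vee=G_{t'}-G_{t'}B^\top(I+BG_{t'}B^\top)^{-1}BG_{t'},$$
$$G_t=G^\vee+G^\vee B'^\top(I-B'G^\vee B'^\top)^{-1}B'G^\vee.$$
The matrix $I-B'G^\vee B'^\top$ is positive definite because $H_t\succ0$. A Cholesky factor of its inverse yields $C$. All these operations, and line 5, cost $O(d^2\sqrt m\,L)$, which is bounded by (B.3).

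*Cost of line 6.* Factor $(I+Z\tilde G_{t'}Z^\top)^{-1}=E^\top E$ and put $Z'=EZ\tilde G_{t'}$. Then $\tilde G_t=\tilde G_{t'}-Z'^\top Z'+Y^\top Y$, so
$$q_{t,i}=q_{t',i}-\|Z'a_i\|_2^2+\|Ya_i\|_2^2.$$
By (2.1) and (B.2), these computations, including the products $AZ'^\top$ and $AY^\top$, cost $O(nd\sqrt{r_\ell})=O(nd\ell\sqrt p/\theta)$.

*Total.* We have $1/\beta=O(L^2/\eta)$, so a time with window $\ell$ costs $O(nd\ell\,\eta^{-2}L^4)$. At most $T/\ell$ times have window $\ell$, and there are $K=O(L)$ window lengths. Line 1 runs at most $1+T/\sqrt d$ times and costs $O(nd^{3/2})$ each time. Summing gives the bound. ∎

## C Centrality

At a central state $d/(2n)\le v_i\le3$, so $|\ln v_i|\le L$. Also
$$\|\mathbf 1\|\le2N\sqrt d,\qquad\|\kappa\mathbf 1\|\le\varepsilon\gamma.\tag{C.1}$$
The mixed norm and its dual $\|\cdot\|_*$ are monotone: decreasing the absolute values of the entries cannot increase them. All constants hidden in $O(\cdot)$ below are absolute and do not depend on $\varepsilon_0$.

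**Lemma C.1.** Consider a central state with $\pi=\mathbf 1$, and let $\bar w\approx_\eta w$. Then $\tau(w)\le2v$, and for all $\phi,g\in\mathbb R^d$,
$$\|A\phi/s\|_\infty\le\sqrt2\,\|\phi\|_{H(\bar w)},\qquad\|g\|_{H(\bar w)^{-1}}\le\mathrm{osc}(g).$$

*Proof.* We have $w=\tilde wv^{2\alpha}\approx_{1/4}\tilde w$, so $\tau(w)\le e^{1/2}\tau(\tilde w)\le e^{1/2+\varepsilon}v\le2v$. It follows that
$$a_i^\top H(\bar w)^{-1}a_i/s_i^2\le e^\eta\sigma_i(w)/v_i\le e^{1/2+2\varepsilon}\le2.$$
The Cauchy–Schwarz inequality gives the first displayed bound. Consequently $x\pm\phi\in\mathcal X$ whenever $\|\phi\|_{H(\bar w)}\le1/\sqrt2$, which gives the second. ∎

**Proof of Lemma 3.3.** In Phase 1 put $Q=0$ and $\bar w=w$. Otherwise let $Q$ be the linear map $h\mapsto A\phi/s$ defined by line (c). In both cases $Q$ is an orthogonal projection for the inner product with weights $\bar v=\bar ws^2\approx_\varepsilon v$, and
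$$\frac{A\Delta x}s=(1-2\alpha)Qh,\qquad\frac{\Delta y}y=(1+2\alpha)\frac{\bar w}w(I-Q)h.$$
Let $h^\sharp=(I-2Q)h$. Outside Phase 1 we have $\|\phi\|_{H(\bar w)}=\|Qh\|_{\bar v}\le\|h\|_{\bar v}$, so Lemma C.1 gives $\|Qh\|_\infty\le2\gamma/N$. As $I-2Q$ is a reflection,
$$\|h^\sharp\|_v\le e^\varepsilon\gamma/N,\qquad\|h^\sharp\|_\infty\le\gamma+4\gamma/N.\tag{C.2}$$
In the same way $A\Delta x/s$ and $\Delta y/y$ have mixed norm at most $2\gamma$. In particular the new $s$ and $y$ are positive.

*First-order expansion.* Let $\mathcal E$ denote any vector of mixed norm $O(\varepsilon\gamma)$. We use $|\ln(1+r)-r|\le r^2$ for $|r|\le1/2$, monotonicity of the norm, and $\gamma=\eta\le\varepsilon$. These give
$$\Delta\ln s=(1-2\alpha)Qh+\mathcal E,\qquad\Delta\ln y=(1+2\alpha)(I-Q)h+\mathcal E.$$
Hence $\|\Delta\ln w\|=O(\gamma)$. Since $v=ys$ and $\tilde w=\pi y^{1-2\alpha}s^{-1-2\alpha}$,
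$$\Delta\ln v=h+2\alpha h^\sharp+\mathcal E,\qquad\xi:=\Delta\ln\tilde w=(1-4\alpha^2)h^\sharp+\mathcal E.$$
By (C.2), $\|\xi\|\le2\gamma$.

*Change of the scores.* For $r\in[0,1]$ let $\sigma_r,\tau_r,P_r$ be evaluated at $\tilde we^{r\xi}$. Then $\tau_r\approx_{5\varepsilon}v$. By Lemma 2.1(3),
$$\Delta\ln\tau(\tilde w)=\int_0^1\Lambda_r\xi\,dr,\qquad\Lambda_r=\mathrm{Diag}(\tau_r)^{-1}\big(\mathrm{Diag}(\sigma_r)-P_r^{(2)}\big).$$
By Lemma 2.1(1), $\Lambda_r$ is self-adjoint for the weights $\tau_r$ and has spectrum in $[0,1]$. By Lemma 2.1(2),
$$\big|(\Lambda_rg)_i-(\sigma_{r,i}/\tau_{r,i})g_i\big|\le2\|g\|_v.\tag{C.3}$$
Thus $\Lambda_r$ has operator norm $O(1)$ in the mixed norm, and
$$\Delta z-h=\int_0^1M_rh^\sharp\,dr+\mathcal E,\qquad M_r=2\alpha I-(1-4\alpha^2)\Lambda_r.$$

*Contraction.* For every $\nu\in[0,1]$ we have $|2\alpha-(1-4\alpha^2)\nu|\le1-2\alpha$. We apply this to the eigenvalues of $\Lambda_r$, and then to the ratios $\sigma_{r,i}/\tau_{r,i}$ in (C.3). Together with (C.2) and $N=14/\alpha$, this gives
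$$N\|M_rh^\sharp\|_v\le e^{6\varepsilon}(1-2\alpha)\gamma,$$
$$\|M_rh^\sharp\|_\infty\le(1-2\alpha)\|h^\sharp\|_\infty+2\|h^\sharp\|_v\le(1-2\alpha)\gamma+7\gamma/N=(1-3\alpha/2)\gamma.$$
Therefore $\|\Delta z-h\|\le(1-3\alpha/2+O(\varepsilon))\gamma$. This is at most $(1-\alpha)\gamma$ when $\varepsilon_0$ is small enough. ∎

**Proof of Theorem 3.4.** Let $\Phi=\sum_i\cosh(\lambda z_i)$. We show by induction that
$$\Phi\le5nN\sqrt d.\tag{C.4}$$
By the choice of $\lambda$, (C.4) implies $\|z\|_\infty\le\varepsilon$. Initially $\tilde w=s^{-2}$ and $v=\tau(\tilde w)$, so $\Phi=n$.

Suppose that (C.4) holds up to the current state, and that the sequences passed to Maintain so far are stable. Then Theorem 3.2 supplies the required approximations for the current step.

*The perturbations are small.* In Phase 1 we have $d/n\le v_0\le2$, so $\|\ln\pi_0\|_\infty\le L$ and $\|f'\|_\infty\le\kappa$. After this phase $\pi=\mathbf 1$. By (C.1), $\|f\|,\|f'\|\le\varepsilon\gamma$ in every step except possibly the last one of Phase 2.

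Consider that step. At the end of Phase 1 we still have $x=x_0$. For $x',x''\in\mathcal X$, the vector $g_1=A^\top y$ at that time satisfies
$$g_1^\top(x'-x'')=\sum_iv_i\frac{(Ax'-b)_i-(Ax''-b)_i}{(Ax_0-b)_i}\le3d\rho.$$
Each of the next $T_2$ steps multiplies $A^\top y$ by $1-\kappa$, so afterwards $\mathrm{osc}(A^\top y)\le\zeta$. Also $\mathrm{osc}(c/\mu)\le\zeta$. By Lemma C.1, the vector $\phi'=H(\bar w)^{-1}(c/\mu-A^\top y)$ has $\|\phi'\|_{H(\bar w)}\le2\zeta$.

Since $f=(\bar w/w)(A\phi'/s)$, we get $\|f\|_v\le3\zeta$, and Lemma C.1 gives $\|f\|_\infty\le4\zeta$. Thus $\|f\|\le4N\zeta=\varepsilon\gamma$, and Lemma 3.3 applies to every step.

*The potential stays bounded.* Put $g=\sinh(\lambda z)$, $\bar g=\sinh(\lambda\bar z)$ and $\psi=\cosh(\lambda z)$. As $\|\bar z-z\|_\infty\le\eta$, we have $|\bar g-g|\le2\lambda\eta\psi$ entrywise. Line (b) ensures $\langle\bar g,h\rangle=-\gamma\|\bar g\|_*$. By Lemma 3.3,
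$$\langle g,\Delta z\rangle\le-\gamma\|\bar g\|_*+\gamma\|g-\bar g\|_*+(1-\alpha)\gamma\|g\|_*\le-\alpha\gamma\|g\|_*+4\lambda\eta\gamma\|\psi\|_*.$$
Since $\|\Delta z\|\le2\gamma\le1/(2\lambda)$, Taylor's theorem gives
$$\Delta\Phi\le\lambda\langle g,\Delta z\rangle+\lambda^2\sum_i\psi_i(\Delta z_i)^2\le\lambda\langle g,\Delta z\rangle+4\lambda^2\gamma^2\|\psi\|_*.$$
From $\psi\le|g|+\mathbf 1$ and $\|\mathbf 1\|_*\le n$ we get $\|g\|_*\ge\|\psi\|_*-n$. By (C.1), $\|\psi\|_*\ge\Phi/(2N\sqrt d)$. Using $4\lambda\eta+4\lambda\gamma=\alpha/2$, we conclude that
$$\Delta\Phi\le-\lambda\gamma\alpha\Big(\frac\Phi{4N\sqrt d}-n\Big).$$
So $\Phi$ does not increase when $\Phi\ge4nN\sqrt d$, and otherwise it increases by at most $n$. This preserves (C.4).

*The sequences stay stable.* We have $\tau(\tilde w)\le2v$ by centrality, and $\tau(w)\le2v$ after Phase 1 by Lemma C.1. By Lemma 3.3, the increments of $\ln\tilde w$ and $\ln w$ have mixed norm $O(\gamma)$, which is at most $1$ for small $\varepsilon_0$. Hence Assumption 1 holds for the new increments. This completes the induction. ∎

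## D Complexity analysis

**Proof of Theorem 3.5.** The last step of Phase 2 adds $A^\top(yf)=c/\mu-A^\top y$ to $A^\top y$, so afterwards $A^\top y=c/\mu$. Each step of Phase 3 multiplies both sides by $1+\kappa$. At the end
$$\mu\le(\Gamma/\zeta)e^{-\kappa T_3/2}\le\delta\Gamma/(3d).$$
The final state is central by Theorem 3.4, so (2.2) bounds the duality gap by $\delta\Gamma$.

The number of steps is $T=O(\sqrt d\,L^5\ln(4n\rho/\delta))$. Line 1 of Algorithm 1 costs $O(nd^{3/2})$. Outside Maintain, a step costs $O(nd+nL)$. Since $\eta^{-2}=O(L^6)$, Theorem 3.2 bounds the total cost of both copies of Maintain by $O(nd^{3/2}+TndL^{11})$. ∎

**Proof of Theorem 3.6.** Discard the rows with $a_i=0$ and $b_i=0$. Rescale the variables, the rows and the objective so that $R=1$, $\|a_i\|_1+|b_i|=1$ and $\|c\|_1\le1$. With $\delta'=\delta/3$, consider
$$\min\ \delta'c^\top x+u\quad\text{subject to}\quad Ax+u\mathbf 1\ge b,\quad-\mathbf 1\le x\le\mathbf 1,\quad0\le u\le4.$$
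This program has $d+1$ variables, $O(n)$ constraints and a constraint matrix of full column rank. At $(0,2)$ every slack is at least $1$, and on the feasible set every slack is at most $5$. So Assumption 2 holds with $\rho=5$ and $\Gamma=6$.

Apply Theorem 3.5 with accuracy $\delta'^2/6$. Since $(x^*,0)$ is feasible, the output satisfies
$$\delta'c^\top x+u\le\delta'c^\top x^*+\delta'^2.$$
As $u\ge0$, this gives $c^\top x\le c^\top x^*+\delta'$. As $|c^\top(x-x^*)|\le2$, it also gives $u\le2\delta'+\delta'^2\le\delta$. Undoing the scaling proves the theorem. ∎

**Proof of Remark 3.7.** The reduction above adds at most one nonzero entry to each row. In Algorithm 2, the matrices $B^\top B$ and $B'^\top B'$ can be formed in
$$O(|\mathcal I|k^2+d^2)=\tilde O(nk^{3/2}\ell+d^2)$$
operations, because $\ell\le\sqrt d$ and $k\le d$.

The vector $q_t$ can be obtained from the low-rank update in $O(nkr_\ell)$ operations, or directly from $\tilde G_t$ in $O(nk^2)$. By (B.2), the cheaper option costs $O(nk^{3/2}\sqrt{r_\ell})=\tilde O(nk^{3/2}\ell)$. The remaining dense algebra costs $\tilde O(d^{5/2})$ per step, and line 1 costs $O(nk^2+d^{5/2})$.

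Summing over windows as in Appendix B gives an amortized cost of $\tilde O(nk^{3/2}+d^{5/2})$ for each of the $\tilde O(\sqrt d\log(n/\delta))$ steps. ∎
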